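\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\para}[1]{\par\medskip\noindent\textbf{#1}\ }

\title{List edge-colouring of hypergraphs beyond the nibble bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For fixed $k\ge3$, we prove that an $n$-vertex $k$-uniform hypergraph with maximum degree $D$ and maximum codegree $C$ has list chromatic index at most
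\[
    D+D(C/D)^{\alpha_k}(\log n)^{O(1)},
    \qquad \alpha_k=\frac{2}{k+\lceil (k-1)/3\rceil}.
\]
The previous exponent, due to Molloy and Reed, was $1/k$.
Ours is asymptotic to $3/(2k)$, and for every $k\ge4$ it exceeds the exponent $1/(k-1)$ that the R\"odl nibble gives for a single matching.
The main step rounds a fractional matching with the same small relative loss on every edge.
It combines a greedy process whose state is exactly a binomial random set with an entropy estimate for the degrees of a Poisson sample of edges.

Among the consequences are the following.
\begin{enumerate}[(i)]
    \item \emph{Steiner systems.} Every $S(2,4,n)$ has list chromatic index at most $n/3+n^{3/5+o(1)}$.
    \item \emph{Orthogonal Latin squares.} The cells of two orthogonal Latin squares of order $n$ can be coloured from any lists of size $n+n^{3/5+o(1)}$ so that each colour class is a common partial transversal.
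\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An edge-colouring of a hypergraph is \emph{proper} if intersecting edges receive different colours, that is, if every colour class is a matching.
The \emph{list chromatic index} $\chi'_{\mathrm{list}}(H)$ is the least $Q$ such that, whenever each edge $e$ is given a list $L(e)$ of $Q$ colours, there is a proper edge-colouring using a colour from $L(e)$ on each $e$.
It is at least the chromatic index $\chi'(H)$, and hence at least the maximum degree.
We study how far above the maximum degree it can be when the \emph{codegree}, the largest number of edges through two vertices, is small.

For $k\ge3$, put
\[
    \alpha_k=\frac{2}{k+\lceil(k-1)/3\rceil}.
\]
We begin with linear hypergraphs, which are those of codegree at most one.
The general statement is Theorem~\ref{thm:colour}.

\begin{theorem}[List colouring of linear hypergraphs]\label{thm:linear}
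    For every $k\ge3$ there is $K=K(k)$ such that every $n$-vertex linear $k$-uniform hypergraph $H$ of maximum degree at most $D$ satisfies
    \[
        \chi'_{\mathrm{list}}(H)\le D+D^{1-\alpha_k}(\log n)^K.
    \]
\end{theorem}

\para{Earlier colouring results.}
Vizing's theorem colours the edges of a graph of maximum degree $D$ with $D+1$ colours.
Finding the right error term for $k$-uniform hypergraphs is a long-standing problem; see the survey~\cite{Survey}.
Pippenger and Spencer~\cite{PS} proved that $\chi'(H)\le D+o(D)$ when the codegree $C$ is $o(D)$, and Kahn~\cite{KahnList} extended this to lists.
In 2000, Molloy and Reed~\cite{MR} obtained
\begin{equation}\label{eq:MR}
    \chi'_{\mathrm{list}}(H)\le D+O\bigl(D(C/D)^{1/k}\log^4(D/C)\bigr).
\end{equation}
Gould and Kelly~\cite{GK} recently improved~\eqref{eq:MR} for hypergraphs whose higher codegrees are smaller than $C$; for linear hypergraphs the exponent remained $1/k$.
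For the ordinary chromatic index, Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} raised the exponent to $1/k+\eta$ for any
\[
    \eta<\frac{k-2}{k(k^3+k^2-2k+2)},
\]
assuming $D\ge\exp((\log n)^{\mu})$ and $C\le D^{1-\gamma}$ for fixed $\mu,\gamma>0$.

\para{The nibble bound.}
If a $D$-regular hypergraph is properly coloured with $(1+\delta)D$ colours, then its largest colour class misses at most a $\delta$-fraction of the vertices.
A colouring bound therefore contains a bound for nearly perfect matchings.
For these, the R\"odl nibble leaves a fraction of about $(C/D)^{1/(k-1)}$, as shown by Alon, Kim and Spencer~\cite{AKS}, Kostochka and R\"odl~\cite{KR} and Vu~\cite{Vu}.
The method stops here for a good reason: in a linear hypergraph, a random vertex set of density much below $D^{-1/(k-1)}$ consists mostly of isolated vertices.
For $k\ge4$, augmenting stars increase the matching exponent by $\Theta(k^{-3})$~\cite{KKMO}.

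All these exponents, for matchings as well as colourings, are $(1+o(1))/k$ as $k$ grows.
Theorem~\ref{thm:linear} shows that this is not the truth, even for list colouring, once the degree exceeds a suitable power of $\log n$.
The first values are as follows.
\[
\begin{array}{l|ccccc}
    k&3&4&5&6&7\\ \hline
    \text{list colouring, Molloy--Reed}&1/3&1/4&1/5&1/6&1/7\\
    \text{one matching, nibble}&1/2&1/3&1/4&1/5&1/6\\
    \text{list colouring, }\alpha_k&1/2&2/5&2/7&1/4&2/9
\end{array}
\]
We do not determine the optimal exponent, and our bound, unlike~\eqref{eq:MR}, contains a power of $\log n$.
Section~\ref{sec:concluding} returns to both points.

\subsection{The general colouring theorem}

Degrees and codegrees need only be bounded within each colour.
Given lists $L$, let $H_c$ consist of the edges whose lists contain $c$.

\begin{theorem}[List colouring]\label{thm:colour}
    For every $k\ge3$ there is $K=K(k)$ with the following property.
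    Let $H$ be an $n$-vertex $k$-uniform hypergraph with lists $L$, and let $1\le C\le D$.
    Suppose that every $H_c$ has maximum degree at most $D$ and codegree at most $C$, and that
    \[
        |L(e)|\ge D+D(C/D)^{\alpha_k}(\log n)^K\qquad(e\in E(H)).
    \]
    Then $H$ has a proper edge-colouring from these lists.
\end{theorem}

Taking $C=1$, and increasing $K$ to absorb the rounding, gives Theorem~\ref{thm:linear}.

For $x\in[0,\infty)^{E(H)}$ and a vertex set $S$, write $x(S)=\sum_{e\supseteq S}x_e$, and abbreviate $x(\{v\})$ to $x(v)$.
We call $x$ a \emph{fractional matching} if $x(v)\le1$ for all $v$.
Kahn~\cite{KahnLP} showed that a fractional matching with small pair weights can be turned into a matching of almost the same size.
For colouring we need a quantitative version that controls each edge separately.

\begin{theorem}[Rounding]\label{thm:round}
    For every $k\ge3$ there is $K_0=K_0(k)$ with the following property.
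    Let $H$ be an $n$-vertex $k$-uniform hypergraph, let $1\le d\le n^k$, and let $x$ be a fractional matching with $x(\{u,v\})\le1/d$ for all distinct $u,v$.
    If $\delta=d^{-\alpha_k}(\log n)^{K_0}\le1$, then there is a random matching $M$ such that
    \[
        \Prob(e\in M)=(1-\delta)x_e\qquad(e\in E(H)).
    \]
\end{theorem}

\subsection{Proof overview}

Define $q$ by $q^2=d^{-\alpha_k}$, and ignore logarithmic factors.
We aim for a loss of order $q^2$ in Theorem~\ref{thm:round}.

Most of the matching comes from a greedy process that grows a vertex set from density about $q$ to density about $1-q$.
A few single-vertex corrections keep this set \emph{exactly} binomial at all times.
Two binomial sets of density about $q$ remain to be covered, namely the initial set and the complement of the final set.
We must cover all but a $q$-fraction of each, which for $k\ge4$ is more than the nibble can do.

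We reverse the order of the choices.
First we sample edges independently, with intensities $qx_e$, so that only an $O(q)$-fraction of them collide.
Then we show that their degree vector can be coupled closely with independent Poisson variables.
By Marton's coupling~\cite{Marton}, it suffices to bound the relative entropy of a slightly perturbed degree vector.

For this bound we start from independent noise, and slowly withdraw the noise while adding edges.
Withdrawing noise costs entropy in proportion to the sensitivity of the density to a single vertex.
Adding edges gains entropy in proportion to its sensitivity to a whole edge.
The main estimate, Claim~\ref{clm:key}, bounds the first sensitivity by the second.
It splits the rest of an edge through $v$ into two parts, and hides one among randomly inserted points and the other among randomly deleted points.
A similar splitting of the queries underlies lower bounds for locally decodable codes~\cite{KdW,AGKM}.
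For earlier uses of entropy in Poisson approximation, see~\cite{KHJ}.

An entropy bound controls only the total loss.
To control each edge, we insert the edges in classes of geometrically decreasing mass.
Finally, we deduce Theorem~\ref{thm:colour} by choosing the colour classes one at a time.

\section{Applications}\label{sec:applications}

Each statement below concerns a linear hypergraph whose degree is a power of its order.
Here $k\ge3$ is fixed, and the proofs are in Section~\ref{sec:applicationproofs}.

\para{Steiner systems.}
A Steiner system $S(2,k,n)$ is a $k$-uniform hypergraph on $n$ points in which every pair lies in exactly one block.
Its chromatic index is at least $(n-1)/(k-1)$, with equality precisely when it is resolvable.

\begin{corollary}\label{cor:steiner}
    Every $S(2,k,n)$ has list chromatic index at most $\frac{n-1}{k-1}+n^{1-\alpha_k}(\log n)^{O(1)}$.
\end{corollary}

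For $k=4$ the error is $n^{3/5+o(1)}$, where~\eqref{eq:MR} gives $n^{3/4+o(1)}$.

\para{Orthogonal Latin squares.}
A \emph{common partial transversal} of several Latin squares is a set of cells with no repeated row, no repeated column, and no repeated symbol in any of the squares.

\begin{corollary}\label{cor:mols}
    Take $k-2$ mutually orthogonal Latin squares of order $n$, and give each cell a list of $n+n^{1-\alpha_k}(\log n)^{O(1)}$ colours.
    The cells can be coloured from their lists so that every colour class is a common partial transversal.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

Hypergraphs are finite and have no repeated edges.
Logarithms are natural, $\ell=\log n$, and implicit constants depend only on $k$.
We may assume $n\ge k\ge3$, so that $\ell\ge\log3>1$.
We write $\mathbb N=\{0,1,\ldots\}$, and $\one_T$ for the indicator vector of $T$.
A \emph{$p$-random set} contains each vertex independently with probability $p$.
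For a nonnegative random variable $U$, put $\widehat U=U/\E U$, and let $\E[U;X\in\cdot\,]$ denote the measure $B\mapsto\E[U\one_{\{X\in B\}}]$.

\subsection{Entropy tools}

For finite measures on a countable set, let $|\omega|$ be the total mass of $\omega$, and let $h(\omega,\nu)=\|\sqrt\omega-\sqrt\nu\|_2$ be the Hellinger distance.
For probability measures, $\KL(\nu\|\mu)=\sum\nu\log(\nu/\mu)$.
The function $h$ is a metric and $h^2$ is jointly convex.
Moreover, $h$ does not increase when both measures are pushed forward by the same map or convolved with the same probability measure.
In particular, for $U,W\ge0$,
\begin{equation}\label{eq:tilt}
    h^2\bigl(\E[UW;X\in\cdot\,],\E[U;X\in\cdot\,]\bigr)
    \le\E\bigl[U(\sqrt W-1)^2\bigr]\le\E\bigl[U(W-1)^2\bigr].
\end{equation}

\begin{lemma}\label{lem:hellinger}
    Let $\nu$ be a probability measure of full support, and let $\omega$ be a finite measure.
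    \begin{enumerate}[(i)]
        \item We have $\sum\nu\log(\omega/\nu)\le|\omega|-1-h^2(\omega,\nu)$.
        \item If $|\omega|=1$ and $\omega\ge r\nu$, where $0<r\le1/2$, then $\KL(\nu\|\omega)=O(\log(1/r))\,h^2(\omega,\nu)$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Put $t=\omega/\nu$.
    For (i), average the inequality $\log t\le2(\sqrt t-1)=t-1-(\sqrt t-1)^2$ over $\nu$.
    For (ii), average $t-1-\log t=O(\log(1/r))(\sqrt t-1)^2$, which holds for $t\ge r$.
\end{proof}

The next lemma is Marton's coupling~\cite{Marton}.
We include the proof because we need the form of the coupling as well as its cost.

\begin{lemma}\label{lem:marton}
    Let $X$ have a law $\nu$ of full support on $\mathbb N^U$, where $U$ is finite, and let $\mu=\bigotimes_v\mu_v$ have full support.
    There are functions $r_v\colon\mathbb N^U\to[0,1]$ with
    \[
        \sum_{v\in U}\E\, r_v(X)^2\le2\KL(\nu\|\mu)
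    \]
    and a procedure, using only $X$ and fresh randomness, whose output has law $\mu$.
    The procedure resamples coordinate $v$ with probability $r_v(X)$ and otherwise leaves it unchanged.
\end{lemma}
\begin{proof}
    Order $U$, and let $\omega_v$ be the conditional law of $X_v$ given the earlier coordinates of $X$.
    Put $t_v=\mu_v(X_v)/\omega_v(X_v)$ and $r_v=(1-t_v)_+$.
    With probability $r_v$, replace $X_v$ by a sample from the law proportional to $(\mu_v-\omega_v)_+$.
    Given the earlier inputs and outputs, the output at $v$ has law $\mu_v$, so the whole output has law $\mu$.
    By the chain rule, $\KL(\nu\|\mu)=\sum_v\E[t_v-1-\log t_v]$, and $t-1-\log t\ge(1-t)_+^2/2$.
\end{proof}

\subsection{Compound Poisson vectors}

Let $X=\sum_T\Po(c_T)\one_T$, where $T$ runs over the nonempty subsets of a finite set and the Poisson variables are independent.
We call $c_T$ the \emph{intensity} of the jump $T$.
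The joint cumulant of any list of coordinates is the total intensity of the jumps containing all of them.
Thus, with repetitions allowed,
\begin{equation}\label{eq:cumulant}
    \E[X_{v_1}\cdots X_{v_r}]
    =\sum_{\Pi}\prod_{I\in\Pi}\ \sum_{T\supseteq\{v_i:\,i\in I\}}c_T,
\end{equation}
where $\Pi$ runs over the partitions of $\{1,\ldots,r\}$.

Suppose now that all singleton intensities are positive.
Let $\nu$ be the law of $X$, let $\mu=\bigotimes_v\Po(\E X_v)$, and define
\begin{equation}\label{eq:palm}
    \nu_T=\E\Bigl[\prod_{v\in T}\widehat X_v;\ X-\one_T\in\cdot\,\Bigr],
    \qquad G_T=\sum\nu\log\frac{\nu_T}{\nu},
    \qquad J_T=h^2(\nu_T,\nu).
\end{equation}
For $T=\{v\}$ we write $\nu_v$ and $J_v$.
Let $\rho_v$ be the law of $\one_{T\setminus\{v\}}$ when $T\ni v$ is chosen with probability $c_T/\E X_v$.

\begin{lemma}\label{lem:compound}
    With this notation, the following hold.
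    \begin{enumerate}[(i)]
        \item If $T=\{v_1,\ldots,v_r\}$, then $\nu_T\ge\nu*\rho_{v_1}*\cdots*\rho_{v_r}$, with equality when $r=1$.
        \item The partial derivative of $\KL(\nu\|\mu)$ with respect to $c_T$ is $G_T$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    The generating function of $\nu$ is $g(y)=\exp\sum_Sc_S(\prod_{v\in S}y_v-1)$, and that of $\nu_T$ is $\partial_{v_1}\cdots\partial_{v_r}g/\prod_{v\in T}\E X_v$.
    One term of this derivative is $g\prod_{v\in T}\partial_v\log g$, which gives the convolution in (i).
    The other terms have nonnegative coefficients, and there are none when $r=1$.

    For (ii), put $f=\nu/\mu$ and note that $\nu_T(y)=f(y+\one_T)\mu(y)$.
    The derivative of $\nu(y)$ is $\nu(y-\one_T)-\nu(y)$.
    The derivative of $\log\mu(y)$ is $\sum_{v\in T}(y_v/\E X_v-1)$, which has mean zero under $\nu$.
    Hence the derivative of $\sum\nu\log f$ is $\E[\log f(X+\one_T)-\log f(X)]=G_T$.
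    Termwise differentiation is valid because $X$ has exponential tails and $|\log f(y)|$ grows at most quadratically, both locally uniformly in the intensities.
\end{proof}

\subsection{Concentration and list colouring}

We quote three further results.

\begin{lemma}[Finner~\cite{Finner}]\label{lem:finner}
    Let $(Y_u)$ be finitely many independent random variables, and let $F_i\ge0$ be a function of $(Y_u)_{u\in S_i}$.
    If $\gamma_i\ge0$ and $\sum_{i:\,u\in S_i}\gamma_i\le1$ for every $u$, then $\E\prod_iF_i^{\gamma_i}\le\prod_i(\E F_i)^{\gamma_i}$.
\end{lemma}

\begin{lemma}[Freedman~\cite{Freedman}]\label{lem:freedman}
    Let $(Z_i)_{i=0}^m$ be a martingale whose increments have absolute value at most $B$ and whose conditional variances always sum to at most $V$.
    Then, for $t>0$,
    \[
        \Prob(Z_m\ge Z_0+t)\le\exp\left(-\frac{t^2}{2(V+Bt)}\right).
    \]
\end{lemma}

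\begin{lemma}[Haxell~\cite{Haxell}]\label{lem:haxell}
    Let $\Delta\ge1$, and give each vertex of a finite graph a list of at least $2\Delta$ colours.
    If each colour in the list of a vertex appears in the lists of at most $\Delta$ of its neighbours, then the graph has a proper vertex-colouring from these lists.
\end{lemma}

\section{Degrees in a Poisson sample of edges}\label{sec:poisson}

In this section and the next, $H$ and $d$ are as in Theorem~\ref{thm:round}.
Set
\[
    a=\lfloor2(k-1)/3\rfloor,\qquad b=\lceil(k-1)/3\rceil,\qquad q=d^{-1/(k+b)}.
\]
Then $a,b\ge1$, $a+b=k-1$, $q^2=d^{-\alpha_k}$ and $\log(1/q)\le\ell$.
These choices give
\begin{equation}\label{eq:exponents}
    \frac1d\le q^{k+1},\qquad \frac1d\le q^{2a+1},\qquad \frac1d=q^{a+2b+1}.
\end{equation}
Since $\delta\le1$ and $K_0$ may be taken large, we can assume that $n$ is sufficiently large and that $q\le\ell^{-2k}$.

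\begin{proposition}\label{prop:entropy}
    Let $z_e\ge0$ be weights on edges of $H$ contained in a vertex set $U$, and let $\sigma_v\ge0$ for $v\in U$.
    Put $\lambda_v=\sigma_v+z(v)$ and $m=\sum_ez_e$.
    Suppose that, for all distinct $u,v\in U$,
    \[
        \frac q{2k}\le\lambda_v\le q,\qquad z(\{u,v\})\le\frac qd.
    \]
    Independently take $\Po(z_e)$ copies of each edge $e$, and let every copy place one token on each of its vertices.
    Place $\Po(\sigma_v)$ further tokens on each $v$.
    Delete each token independently with probability $q$, and then add $\Po(q\lambda_v)$ new tokens at each $v$.
    The law $\nu$ of the resulting vector of token counts satisfies
    \[
        \KL\Bigl(\nu\,\Big\|\bigotimes_{v\in U}\Po(\lambda_v)\Bigr)=O(\ell^{2k+2}q^2m).
    \]
\end{proposition}

It will matter that the bound is proportional to the total edge weight $m$, however many vertices these edges touch.

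\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
    Put $\eps=\ell^{-2}$ and $\beta=\ell^{2k}q^2\le1$.

    \para{The interpolation.}
    For $0\le\theta\le1$, let $s=s(\theta)=q+\eps(1-\theta)$.
    Take $\Po(\theta z_e)$ copies of each edge and $\Po(\theta\sigma_v)$ further tokens at each $v$, together with $\Po(s\lambda_v/(1-s))$ \emph{noise tokens} at $v$.
    Delete every token independently with probability $s$.
    Let $X_v$ and $R_v$ count the retained and the deleted tokens at $v$, and let $N_v$ count the retained noise tokens.
    The variables $N_v\sim\Po(s\lambda_v)$ are independent of each other and of $X-N$.
    Since $\E X_v=(\theta(1-s)+s)\lambda_v$, we have
    \begin{equation}\label{eq:means}
        \frac{\eps q}{4k}\le\E X_v\le\lambda_v,\qquad s\,\E X_v\le\E R_v\le1.
    \end{equation}
    The vector $X$ is compound Poisson, with intensities
    \begin{equation}\label{eq:intensities}
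        c_T=\theta z(T)(1-s)^{|T|}s^{k-|T|}+
        \begin{cases}
            \theta(1-s)\sigma_v+s\lambda_v,&T=\{v\},\\
            0,&2\le|T|\le k.
        \end{cases}
    \end{equation}
    From now on $\nu$ denotes the law of this vector, and $\mu,\nu_T,G_T,J_T$ are as in~\eqref{eq:palm}.
    Let $\Phi(\theta)=\KL(\nu\|\mu)$.
    Then $\Phi(0)=0$, and $\Phi(1)$ is the quantity to be bounded.

    \begin{claim}\label{clm:moments}
        Let $|T|\le2k$, and for each $u\in T$ let $\xi_u$ be one of $X_u$ and $R_u$.
        Then $\E\prod_{u\in T}\widehat\xi_u=1+O(\beta)$.
        If the factors indexed by $T'\subseteq T$ are squared, the expectation is $O(\prod_{u\in T'}1/\E\xi_u)$.
    \end{claim}
    \begin{proof}[Proof of Claim~\ref{clm:moments}]
        Apply~\eqref{eq:cumulant} to the compound Poisson vector $(X,R)$.
        Consider a block of the partition, with underlying vertex set $S$, and first suppose that no vertex is repeated in it.
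        After normalization, the block contributes $1$ if $|S|=1$ and $0$ if $|S|>k$.
        If $2\le|S|\le k$, the retention and deletion probabilities cancel against those in the means.
        The contribution is then
        \[
            \frac{\theta z(S)}{\prod_{u\in S}\E(X_u+R_u)}
            \le\frac qd\left(\frac{4k}{\eps q}\right)^k=O(\beta),
        \]
        by~\eqref{eq:exponents} and~\eqref{eq:means}.
        A vertex $u$ occurring twice in a block multiplies its contribution by $1/\E\xi_u\ge1$.
        There are $O(1)$ partitions, so both assertions follow.
    \end{proof}

    \para{From edges to vertices.}
    Call $v$ \emph{loaded} if $z(v)\ge\lambda_v/2$.

    \begin{claim}\label{clm:key}
        Let $v$ be loaded, and put $\pi_e=z_e/z(v)$ for $e\ni v$.
        Then
        \[
            J_v\le3\sum_{e\ni v}\pi_eJ_e+O(\beta/s).
        \]
    \end{claim}
    \begin{proof}[Proof of Claim~\ref{clm:key}]
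        For each $e\ni v$, split $e\setminus\{v\}$ into sets $A_e$ and $B_e$ of sizes $a$ and $b$.
        Define
        \[
            W_e=\prod_{u\in A_e}\widehat N_u,\qquad
            W'_e=\prod_{u\in A_e}\widehat X_u\prod_{u\in B_e}\widehat R_u.
        \]
        We translate both $\nu$ and $\nu_e$ by $\one_{A_e}$.
        Size-biasing a Poisson variable adds one to it, so the translate of $\nu$ is $\E[W_e;X\in\cdot\,]$.
        The translate of $\nu_e$ is
        \[
            \E\Bigl[\prod_{u\in e}\widehat X_u;\ X-\one_{\{v\}}-\one_{B_e}\in\cdot\,\Bigr]
            =\E\bigl[\widehat X_vW'_e;\ X-\one_{\{v\}}\in\cdot\,\bigr].
        \]
        To see this equality, take $u\in B_e$, and condition on $X_u+R_u=j$ and on all counts at other vertices.
        For a bounded function $g$,
        \[
            \frac{\E[X_u\,g(X_u-1)]}{1-s}
            =j\,\E\, g\bigl(\operatorname{Bin}(j-1,1-s)\bigr)
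            =\frac{\E[R_u\,g(X_u)]}{s}
        \]
        when $j\ge1$, and both outer expressions vanish when $j=0$.
        The unconditional means of $X_u$ and $R_u$ are in the ratio $(1-s):s$.
        We may therefore replace $\widehat X_u$ by $\widehat R_u$ and remove the shift at $u$, for one $u\in B_e$ at a time.

        Let $W=\sum_e\pi_eW_e$ and $W'=\sum_e\pi_eW'_e$.
        Translation preserves $h$, so joint convexity gives
        \[
            h^2\Bigl(\E[W;X\in\cdot\,],\ \E\bigl[\widehat X_vW';X-\one_{\{v\}}\in\cdot\,\bigr]\Bigr)
            \le\sum_e\pi_eJ_e.
        \]
        Replacing $W$ and $W'$ by $1$ turns these two measures into $\nu$ and $\nu_v$.
        By the triangle inequality and~\eqref{eq:tilt},
        \begin{equation}\label{eq:triangle}
            J_v\le3\sum_e\pi_eJ_e+3\,\E(W-1)^2+3\,\E\bigl[\widehat X_v(W'-1)^2\bigr].
        \end{equation}

        Expand the last two expectations over pairs $e,e'\ni v$.
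        If $e\cap e'=\{v\}$, then $\E[(W_e-1)(W_{e'}-1)]=0$, while Claim~\ref{clm:moments} gives $\E[\widehat X_v(W'_e-1)(W'_{e'}-1)]=O(\beta)$.
        The remaining pairs have total weight $\sum\pi_e\pi_{e'}=O(1/d)$, because $z(v)\ge q/(4k)$ and $z(\{u,v\})\le q/d$.
        For these pairs we use Cauchy--Schwarz and the bounds
        \[
            \E W_e^2=O\bigl((sq)^{-a}\bigr),\qquad
            \E\bigl[\widehat X_v(W'_e)^2\bigr]=O\bigl(\eps^{-k}q^{-a}(sq)^{-b}\bigr).
        \]
        The first holds because the $N_u$ are independent Poisson variables, and the second follows from Claim~\ref{clm:moments} and~\eqref{eq:means}.
        Since $s\ge q$ and $a,b\ge1$, the inequalities~\eqref{eq:exponents} give
        \[
            \frac{(sq)^{-a}}d\le q\Bigl(\frac qs\Bigr)^a\le\frac{q^2}s,
            \qquad
            \frac{q^{-a}(sq)^{-b}}d=q\Bigl(\frac qs\Bigr)^b\le\frac{q^2}s.
        \]
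        Hence both expectations in~\eqref{eq:triangle} are $O(\beta/s)$.
    \end{proof}

    Put $\mathcal D=\sum_ez_eJ_e+\sum_v\sigma_vJ_v$.
    A vertex that is not loaded has $\lambda_v\le2\sigma_v$.
    A loaded vertex has $\lambda_v\le2z(v)$, and $\sum_vz(v)=km$.
    Claim~\ref{clm:key} therefore yields
    \begin{equation}\label{eq:site}
        \sum_v\lambda_vJ_v=O(\mathcal D+\beta m/s).
    \end{equation}

    \para{The derivative of the entropy.}
    Let $1\le|T|\le k$.
    We have $|\nu_T|=1+O(\beta)$ by Claim~\ref{clm:moments}, and $|\nu_T|=1$ for singletons.
    Thus Lemma~\ref{lem:hellinger}(i) gives
    \begin{equation}\label{eq:Gupper}
        G_T\le-J_T+O(\beta)\one_{\{|T|\ge2\}}.
    \end{equation}
    For a lower bound, let $\omega$ be the convolution in Lemma~\ref{lem:compound}(i).
    By~\eqref{eq:means} and~\eqref{eq:intensities}, each $\rho_v$ gives mass at least $s\ge q$ to the zero vector, so $\omega\ge q^k\nu$.
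    Convolving with one $\rho_v$ at a time gives $h(\omega,\nu)\le\sum_{v\in T}h(\nu*\rho_v,\nu)=\sum_{v\in T}\sqrt{J_v}$.
    Hence Lemma~\ref{lem:hellinger}(ii) implies
    \begin{equation}\label{eq:Glower}
        -G_T\le\KL(\nu\|\omega)=O(\ell)\sum_{v\in T}J_v.
    \end{equation}

    Regard~\eqref{eq:intensities} as a function of the two variables $\theta$ and $s$.
    By Lemma~\ref{lem:compound}(ii),
    \[
        \Phi'(\theta)=\sum_T(\partial_\theta c_T)G_T-\eps\sum_T(\partial_sc_T)G_T.
    \]
    Every $\partial_\theta c_T$ is nonnegative.
    It is at least $z_e/2$ for $T=e$, and at least $\sigma_v/2$ for $T=\{v\}$.
    Also $\sum_{|T|\ge2}\partial_\theta c_T\le m$.
    By~\eqref{eq:Gupper}, the first sum is at most $-\mathcal D/2+O(\beta m)$.

    For the second sum, we have $\sum_{T\ni v}|\partial_sc_T|=O(\lambda_v)$ and $\sum_{|T|\ge2}|\partial_sc_T|=O(m)$.
    By~\eqref{eq:Gupper} and~\eqref{eq:Glower}, its absolute value is $O(\beta m+\ell\sum_v\lambda_vJ_v)$.
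    Using~\eqref{eq:site}, we obtain
    \[
        \Phi'(\theta)\le-\Bigl(\frac12-O(\eps\ell)\Bigr)\mathcal D
        +O\Bigl(\beta m+\frac{\eps\ell\beta m}{s}\Bigr).
    \]
    Since $\eps\ell=1/\ell$ and $n$ is large, the first term is nonpositive.
    Finally, $\int_0^1\eps\dd\theta/s(\theta)\le\log(1/q)\le\ell$, so $\Phi(1)=O(\ell^2\beta m)$, as required.
\end{proof}

\section{Rounding fractional matchings}\label{sec:rounding}

Let $x$ be as in Theorem~\ref{thm:round}.
Replacing each $x_e$ by $(x_e+n^{-3k})/(1+1/d)$ preserves the bounds on vertex and pair weights, and decreases no entry by more than a fraction $1/d\le q^2$.
We may thus assume that
\[
    x_{\min}:=\min_ex_e\ge n^{-3k}/2.
\]
The convex hull of the indicator vectors of matchings is down-closed in the nonnegative orthant.
By separation, it is enough to find, for each $w\in[0,\infty)^{E(H)}$, a random matching $M$ with
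\begin{equation}\label{eq:goal}
    \E\, w(M)\ge\bigl(1-O(\ell^{k+1}q^2)\bigr)\,w\cdot x,
\end{equation}
where $w(M)=\sum_{e\in M}w_e$.
Fix such a $w$, and put $p=1-\mathrm e^{-q}\in[q/2,q]$.

\subsection{Covering a sparse random set}

\begin{lemma}\label{lem:sparse}
    There is a joint distribution of a matching $M$ and a $p$-random set $Y$ such that every edge of $M$ lies in $Y$ and
    \[
        \E\, w(M)\ge\bigl(1-O(\ell^{k+1}q)\bigr)\,q\,w\cdot x.
    \]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
    For a set $F$ of edges, write $\|F\|=\sum_{e\in F}x_e$ and $x_F(v)=\sum_{e\in F,\,e\ni v}x_e$.

    \para{The classes.}
    Call $F$ \emph{closed} if it contains all edges through every vertex $v$ with $x_F(v)>1-1/(2k)$.
    The smallest closed set $\overline F\supseteq F$ is obtained by treating such vertices one at a time, and each step adds mass at most $1/(2k)$.
    If there are $r$ steps, then
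    \[
        r\Bigl(1-\frac1{2k}\Bigr)\le k\|\overline F\|\le k\|F\|+\frac r2.
    \]
    Hence $r\le3k\|F\|$ and $\|\overline F\|\le3\|F\|$.

    List the edges in order of decreasing $w_e$.
    Put $F_0=\varnothing$, and for $j\ge1$ let $F_j$ be the closure of the longest initial segment of mass at most $2^jx_{\min}$.
    These sets are nested and closed, $\|F_j\|\le3\cdot2^jx_{\min}$, and $F_{j_*}=E(H)$ for some $j_*=O(\ell)$.
    Call $F_j\setminus F_{j-1}$ the \emph{$j$th class}, and let $U_j$ be the set of vertices in its edges.
    Define $\lambda_v^j=q(1-x_{F_j}(v))$.
    Since $F_{j-1}$ is closed,
    \begin{equation}\label{eq:capacity}
        \frac q{2k}\le\lambda_v^{j-1}\le q\qquad(v\in U_j).
    \end{equation}

    \para{The coupling.}
    Independently sample $\Po(qx_e)$ copies of every edge $e$.
    For $j=j_*,\ldots,0$ we construct a configuration of tokens whose count vector $Z^j$ has law $\bigotimes_v\Po(\lambda_v^j)$ and is independent of the sampled copies in classes $1,\ldots,j$.
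    Start with an independent sample $Z^{j_*}$.

    At stage $j$ we pass from $Z^j$ to $Z^{j-1}$, changing nothing outside $U_j$.
    Add the tokens of the sampled copies in class $j$.
    Delete each token on $U_j$ independently with probability $q$, and add $\Po(q\lambda_v^{j-1})$ new tokens at each $v\in U_j$.
    By~\eqref{eq:capacity}, Proposition~\ref{prop:entropy} applies with $z_e=qx_e$ on class $j$ and $\sigma_v=\lambda_v^j$.
    Now apply Lemma~\ref{lem:marton} to the counts on $U_j$.
    When a coordinate is resampled, delete all its tokens and put in the required number of new ones.
    The result is $Z^{j-1}$, and the resampling probabilities $r_v^j$ satisfy
    \begin{equation}\label{eq:resample}
        \sum_{v\in U_j}\E(r_v^j)^2=O\bigl(\ell^{2k+2}q^3\,2^jx_{\min}\bigr).
    \end{equation}

    As $\lambda_v^0=q$, the set $Y=\{v:Z_v^0\ge1\}$ is $p$-random.
    Call a sampled copy \emph{lost} if it meets another sampled copy or one of its tokens is ever deleted.
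    The other copies form a matching $M$ inside $Y$.

    \para{The loss.}
    Let $F$ be a nonempty initial segment of the list of edges, and let $i\ge1$ be least with $\|F\|\le2^ix_{\min}$.
    Then $F\subseteq F_i$ and $2^ix_{\min}\le2\|F\|$.
    The expected number of sampled copies of edges of $F$ is $q\|F\|$.
    A given copy meets another with probability at most $kq$, and is affected by the independent deletions with probability at most $kj_*q$.

    It remains to count losses from resampling.
    The tokens of these copies are present only at stages $j\le i$.
    The number $Q_v$ of these copies through $v$ is Poisson with mean $qx_F(v)\le1$, so $\sum_v\E Q_v^2\le2kq\|F\|$.
    Resampling uses fresh randomness.
    By Cauchy--Schwarz and~\eqref{eq:resample}, the expected number of copies it affects is at most
    \[
        \sum_{j\le i}\sum_{v\in U_j}\E[Q_vr_v^j]
        =O\Bigl(\sum_{j\le i}\sqrt{q\|F\|}\sqrt{\ell^{2k+2}q^32^jx_{\min}}\Bigr)
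        =O\bigl(\ell^{k+1}q^2\|F\|\bigr).
    \]
    Thus every initial segment $F$ has $O(\ell^{k+1}q)\,q\|F\|$ lost copies in expectation.
    The vector $w$ is a nonnegative combination of indicators of initial segments, and the lemma follows.
\end{proof}

\subsection{A greedy process with binomial marginals}

We next define a continuous-time Markov chain $(Y_t)_{p\le t\le1-p}$ on vertex sets.
As in the generator approach to Stein's method~\cite{Barbour}, we compare it with a chain whose coordinates move independently.
Here the difference can be cancelled exactly.

Fix a linear order of the vertices.
For a state $Y$ at time $t$, put
\[
    y_u^1=\frac{\one_{\{u\in Y\}}}t,\qquad
    y_u^0=\frac{\one_{\{u\notin Y\}}}{1-t},\qquad
    g_{e,v}=\prod_{\substack{u\in e\\u<v}}y_u^1\prod_{\substack{u\in e\\u>v}}y_u^0,\qquad
    \phi_v=1-\sum_{e\ni v}x_eg_{e,v}.
\]
Note that $\phi_v$ does not depend on whether $v\in Y$.
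The chain has three kinds of transition.
\begin{enumerate}[(1)]
    \item An edge $e$ disjoint from $Y$ is \emph{selected}, and its vertices join $Y$, at rate $x_e/(1-t)^k$.
    \item A vertex $v\notin Y$ joins $Y$ at rate $(\phi_v)_+/(1-t)$.
    \item A vertex $v\in Y$ is \emph{released}, and leaves $Y$, at rate $(-\phi_v)_+/t$.
\end{enumerate}
Let $\tau=\min\{t,1-t\}$ and $\psi(t)=\ell q^2/\tau\le1$.
Call a release of $v$ at time $t$ \emph{ordinary} if $\phi_v\ge-\psi(t)$, and \emph{exceptional} otherwise.

\begin{lemma}\label{lem:process}
    If $Y_p$ is $p$-random, then $Y_t$ is $t$-random for every $t\in[p,1-p]$.
    Moreover, the probability that an exceptional release occurs is at most $n^{-10k}$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:process}]
    Let $\mu_t$ be the law of a $t$-random set, so that $\partial_t\mu_t(Y)=\mu_t(Y)\sum_v(y_v^1-y_v^0)$.
    Under $\mu_t$, the net flow of probability into $Y$, divided by $\mu_t(Y)$, is
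    \[
        \sum_ex_e\Bigl(\prod_{u\in e}y_u^1-\prod_{u\in e}y_u^0\Bigr)+\sum_v\phi_v(y_v^1-y_v^0).
    \]
    The difference of products telescopes to $\sum_{v\in e}g_{e,v}(y_v^1-y_v^0)$.
    By the definition of $\phi_v$, the display equals $\sum_v(y_v^1-y_v^0)$.
    Thus $\mu_t$ solves the forward equation, which proves the first assertion.

    Fix $v$ and $t$.
    Under $\mu_t$, the variable $\tau^{k-1}g_{e,v}$ lies in $[0,1]$, has mean $\tau^{k-1}$, and depends only on the vertices of $e\setminus\{v\}$.
    The bound on pair weights lets us apply Lemma~\ref{lem:finner} with exponents $dx_e$.
    For $\gamma>0$ it gives
    \[
        \E\exp\Bigl(\gamma d\tau^{k-1}\sum_{e\ni v}x_eg_{e,v}\Bigr)
        \le\exp\bigl(d\tau^{k-1}(\mathrm e^\gamma-1)\bigr).
    \]
    By~\eqref{eq:exponents} and $\tau\ge q/2$, we have $d\tau^{k-1}\ge2^{-k}\tau^2/q^4$.
    The Chernoff bound now gives
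    \[
        \Prob\bigl(\phi_v<-\psi(t)\bigr)\le\exp\bigl(-\psi(t)^2d\tau^{k-1}/3\bigr)\le\exp\bigl(-2^{-k}\ell^2/3\bigr).
    \]
    The release rate of $v$ never exceeds $p^{-k}\le d\le n^k$.
    Summing over $v$ and integrating over $t$ bounds the expected number of exceptional releases by $n^{-10k}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:round}}

\begin{proof}
    Sample a pair $(M_-,Y_p)$ from Lemma~\ref{lem:sparse}, and run the chain from $Y_p$ with fresh randomness.
    The complement of $Y_{1-p}$ is $p$-random.
    Sample a matching $M_+$ inside it, using the conditional law from Lemma~\ref{lem:sparse}.
    Regard the edges of $M_-$ as selected at time $p$, and discard a selection if one of its vertices is released at a later time.

    A vertex must be released between any two selections containing it, so the surviving selections are pairwise disjoint.
    They all lie in $Y_{1-p}$, and hence form a matching $M$ together with $M_+$.
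    We verify~\eqref{eq:goal}.

    Whatever the history, ordinary releases of a given vertex occur at rate at most $\psi(t)/t$.
    An edge of $M_-$ is therefore discarded by an ordinary release with conditional probability at most
    \[
        k\int_p^{1-p}\frac{\psi(t)}t\dd t=O(\ell q).
    \]
    By Lemma~\ref{lem:process}, the chain selects $e$ at expected rate exactly $x_e$ at every time.
    The expected number of its selections is thus $(1-2p)x_e$.
    The expected number followed by an ordinary release of one of its vertices is at most
    \[
        kx_e\int_p^{1-p}\int_t^{1-p}\frac{\psi(t')}{t'}\dd t'\dd t
        \le kx_e\int_p^{1-p}\psi(t')\dd t'=O(\ell^2q^2x_e).
    \]
    The selection rate of $e$ is at most $p^{-k}/d\le1$, so its number of selections, including a possible one in $M_-$, has second moment $O(1)$.
    By Cauchy--Schwarz and Lemma~\ref{lem:process}, exceptional releases discard only $O(n^{-5k})=O(q^2x_e)$ of them in expectation.

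    Adding the contributions of the chain, $M_-$ and $M_+$, and using $p\le q$, we obtain
    \[
        \E\, w(M)\ge\bigl(1-2p+2q-O(\ell^{k+1}q^2)\bigr)\,w\cdot x
        \ge\bigl(1-O(\ell^{k+1}q^2)\bigr)\,w\cdot x.\qedhere
    \]
\end{proof}

\section{From rounding to list colouring}\label{sec:colouring}

Building a colouring from successive random matchings goes back to Pippenger and Spencer~\cite{PS}.
Reductions that use only the edge marginals of these matchings are familiar from online edge-colouring of graphs~\cite{CPW,BSVW}.
We process the colours in a random order, so that all edges competing for a colour have used nearly the same part of their lists.

\begin{proof}[Proof of Theorem~\ref{thm:colour}]
    The required list size is increasing in $C$ and $D$, so we may assume $D\le n^k$.
    Let $K_0\ge1$ be as in Theorem~\ref{thm:round}, and put
    \[
        \eta=\ell^{2K_0}(C/D)^{\alpha_k}.
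    \]
    Since $\alpha_k\le1/2$, we have $\eta^2D\ge\ell^4$ and $\eta\ge C/D$.
    If $n$ is bounded or $\eta>\ell^{-2}$, then for large $K$ the lists have size at least $2kD$, and Lemma~\ref{lem:haxell} applies to the line graph.
    We may therefore assume that $n$ is large and $\eta\le\ell^{-2}$.
    Shorten all lists to the same size $Q=\lceil(1+3\eta\ell)D\rceil\le2D$.

    \para{The schedule.}
    Define
    \[
        s_0=1,\qquad s_j=s_{j-1}-\frac1D\Bigl(1-\frac\eta{s_{j-1}}\Bigr),
    \]
    and stop at the first index $r$ with $s_r\le2\eta$.
    Each step has length between $1/(2D)$ and $1/D$, so $s_r\ge\eta$.
    Using $1/(1-y)\le1+2y$ for $0\le y\le1/2$, we get
    \begin{equation}\label{eq:length}
        r=\sum_{j=1}^r\frac{D(s_{j-1}-s_j)}{1-\eta/s_{j-1}}
        \le D+2\eta D\log(1/s_r)\le(1+2\eta\ell)D.
    \end{equation}

    Order the colours by independent uniform labels in $[0,1]$.
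    Given the label $t$ of $c\in L(e)$, the position of $c$ in $L(e)$ is $1+\operatorname{Bin}(Q-1,t)$.
    There are at most $2n^{2k}$ pairs $(e,c)$.
    By Hoeffding's inequality, we can fix an order in which the positions of any colour in any two lists differ by $O(\sqrt{D\ell})$, and hence by at most $\eta D$.

    Call $c$ \emph{early} for $e$ if its position $j=j(e,c)$ in $L(e)$ is at most $r$.
    For a colour $c$ that is early for some edge, let $\sigma_c$ be the minimum of $s_{j(e,c)-1}$ over these edges.
    These values exceed $2\eta$ and differ from each other by at most $\eta$, so
    \begin{equation}\label{eq:sync}
        2\eta<\sigma_c\le s_{j(e,c)-1}\le2\sigma_c.
    \end{equation}

    \para{The colouring process.}
    Process the colours in order, skipping those that are early for no edge.
    On reaching $c$, set
    \[
        x_e=1-\frac{s_j}{s_{j-1}},\qquad j=j(e,c),
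    \]
    for each uncoloured edge $e$ for which $c$ is early, and set $x_e=0$ for all other edges.
    Then $x_e\le1/(\sigma_cD)$, so $x(\{u,v\})\le C/(\sigma_cD)$.
    Stop the process unless
    \begin{equation}\label{eq:slack}
        x(v)\le1-\frac\eta{4\sigma_c}\qquad\text{for every }v.
    \end{equation}
    If~\eqref{eq:slack} holds, apply Theorem~\ref{thm:round} to $x/(1-\eta/(4\sigma_c))$ with $d=\sigma_cD/(2C)\ge1$.
    Its loss satisfies
    \[
        d^{-\alpha_k}\ell^{K_0}\le\frac{2\ell^{K_0}(C/D)^{\alpha_k}}{\sigma_c}\le\frac\eta{4\sigma_c}.
    \]
    After randomly omitting edges, we obtain a matching with marginals exactly $x$, conditional on the past.
    Give its edges colour $c$.

    For each edge $e$, let $\xi_e=\one_{\{e\text{ is uncoloured}\}}/s_j$, where $j$ is the number of its early colours processed so far.
    We freeze these variables if the process stops.
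    When the $j$th colour of an uncoloured edge $e$ is processed, where $j\le r$, the variable $\xi_e$ changes by $(x_e-I_e)/s_j$, where $I_e$ indicates that $e$ receives this colour.
    Thus $\xi_e$ is a martingale starting at $1$.

    \begin{claim}\label{clm:martingale}
        Fix a set $F$ of at most $D$ edges through a vertex, numbers $0\le\gamma_e\le1/D$ for $e\in F$, and a point of the schedule.
        Suppose that the denominator $s_j$ scheduled for each $e\in F$ at that point is at least $\sigma$.
        Then, with probability at least $1-\exp(-\ell^4/64)$, at that point
        \[
            \sum_{e\in F}\gamma_e\xi_e\le\sum_{e\in F}\gamma_e+\frac\eta{4\sigma}.
        \]
    \end{claim}
    \begin{proof}[Proof of Claim~\ref{clm:martingale}]
        At most one edge of $F$ receives any given colour.
        Each increment of $\sum_e\gamma_e\xi_e$ is therefore, up to sign, a variable with values in $[0,1/(\sigma D)]$ minus its conditional mean.
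        Its conditional variance is at most $\sum_e\gamma_e^2x_e/s_{j(e,c)}^2$, summed over the edges of $F$ for which the current colour $c$ is early.
        Over all steps, an edge $e$ contributes at most
        \[
            \gamma_e^2\sum_j\frac1{s_j}\Bigl(\frac1{s_j}-\frac1{s_{j-1}}\Bigr)\le\frac1{\sigma^2D^2}.
        \]
        Apply Lemma~\ref{lem:freedman} with $B=1/(\sigma D)$, $V=1/(\sigma^2D)$ and $t=\eta/(4\sigma)$.
        The failure probability is at most $\exp(-\eta^2D/64)$.
    \end{proof}

    We use the claim twice for each pair $(v,c)$ such that $v$ lies in an edge of $H_c$.
    First, take the edges through $v$ for which $c$ is early, if there are any.
    Let $\gamma_e=s_{j-1}-s_j$ with $j=j(e,c)$, let $\sigma=\sigma_c$, and use the point just before $c$ is processed.
    By~\eqref{eq:sync}, $\sum_e\gamma_e\le1-\eta/(2\sigma_c)$.
    If the process reaches $c$, then $\sum_e\gamma_e\xi_e=x(v)$, so the conclusion of the claim gives~\eqref{eq:slack} at $v$.

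    Second, take all edges of $H_c$ through $v$, with $\gamma_e=1/D$ and $\sigma=s_r$, at the end of the schedule.
    If the process has not stopped, the conclusion says that at most $2s_rD\le4\eta D$ of these edges are uncoloured.

    There are $O(n^{2k})$ applications in all, so with positive probability every conclusion holds.
    The process then never stops, and the uncoloured part of each $H_c$ has maximum degree at most $4\eta D$.

    \para{Finishing the colouring.}
    A colour whose position in some list exceeds $r+\eta D$ is early for no edge, and so has not been used.
    By~\eqref{eq:length}, each list contains at least $(\ell-1)\eta D\ge8k\eta D$ such colours.
    Restrict the lists of the uncoloured edges to these colours.
    An uncoloured edge meets at most $4k\eta D$ uncoloured edges whose lists contain a given colour.
    Lemma~\ref{lem:haxell} now extends the colouring to all of $H$.
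\end{proof}

\section{Proofs of the applications}\label{sec:applicationproofs}

\begin{proof}[Proof of Corollary~\ref{cor:steiner}]
    The system is linear and regular of degree $(n-1)/(k-1)$, so Theorem~\ref{thm:linear} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mols}]
    Take a vertex for each row, each column, and each symbol of each square.
    A cell gives the edge formed by its row, its column and its $k-2$ symbols.
    This $k$-uniform hypergraph has $kn$ vertices and is $n$-regular.
    It is linear because the squares are Latin and mutually orthogonal, and its matchings are the common partial transversals.
    Now apply Theorem~\ref{thm:linear}.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We have raised the exponent in the error term for list edge-colouring from $1/k$ to about $3/(2k)$.
Three limitations of the argument suggest further problems.

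\para{The optimal exponent.}
The value of $\alpha_k$ balances two losses.
The entropy estimate improves as the Poisson sample becomes denser, while collisions within the sample cost $q^2$ per vertex.
A version of Proposition~\ref{prop:entropy} for random matchings would avoid the collisions.
We have no reason to think that $\alpha_k$ is optimal.
The standard obstructions to nearly perfect matchings in linear hypergraphs~\cite{Survey} leave room for any exponent below $1$.

\begin{question}
    Is there $\alpha>0$, independent of $k$, such that Theorem~\ref{thm:linear} holds with $\alpha$ in place of $\alpha_k$?
\end{question}

The proof in Section~\ref{sec:colouring} uses only that $0<\alpha_k\le1/2$.
Any improvement of the exponent in Theorem~\ref{thm:round}, up to $1/2$, therefore carries over to list colouring.

\para{Dependence on the order.}
The union bounds and the number of classes in Lemma~\ref{lem:sparse} introduce powers of $\log n$.
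Our coupling is global, so the local lemma does not remove them in the usual way.

\begin{question}
    Does Theorem~\ref{thm:linear} hold with $\log D$ in place of $\log n$, for all $D\ge3$?
\end{question}

\para{Algorithms.}
Lemma~\ref{lem:marton} uses conditional probabilities of the degree vector of a random edge set, and the choice of $M_+$ requires sampling a matching given its surrounding set.
We do not know how to do either efficiently.
It would be interesting to decide whether colourings as in Theorem~\ref{thm:linear} can be found in polynomial time.

\end{document}
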